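# A Sharp Renormalisation Threshold for the Fractional Φ³ Equation in the Subcriticality Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fractional $\Phi^3$ equation with space-time white noise is locally subcritical for $\rho>d/3$, and its regularity structure grows without bound as $\rho\searrow d/3$. We determine what happens to its solutions in this limit for $d=1,2$. Let $g$ be the ratio of the noise intensity to $3\rho-d$. There is a discontinuous transition at an explicit value $g_c$, given by the sharp Sobolev constant and the one-loop beta function. Below $g_c$, a deterministic counterterm renormalises the equation uniformly in $\rho$. We find the exact exponential rate of the lifetime and a Gaussian limit with renormalised friction. Above $g_c$, and in particular at fixed noise intensity, the counterterm needed for solvability has exponentially large random fluctuations, whose rate we also determine. The proof uses convexity, homogenisation and Gaussian concentration, and involves no expansion in trees.

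## 1 Introduction

This paper concerns the stochastic partial differential equation (SPDE)
$$\partial_tu=\Delta^{\rho/2}u+u^2-c+\zeta,\qquad \zeta=\sqrt{2\theta}\,\varrho_\delta*\xi,\tag{1.1}$$
on the unit torus $\mathbb T^d$. Here $\Delta^{\rho/2}=-(-\Delta)^{\rho/2}$, $\xi$ is space-time white noise, and $c$ is a deterministic counterterm. The mollifier is $\varrho_\delta(t,x)=\delta^{-d-\rho}\varrho(t/\delta^\rho,x/\delta)$, with $\varrho$ a fixed smooth, compactly supported probability density. Every quadratic nonlinearity, including one with a linear counterterm, reduces to (1.1) by an affine change of $u$.

Berglund and Kuehn [6] showed that (1.1) is locally subcritical exactly when
$$\varepsilon:=3\rho-d>0,$$
and that the number of symbols of negative homogeneity grows exponentially in $1/\varepsilon$. For fixed $\varepsilon$, the limit $\delta\to0$ is the subject of regularity structures [19, 9, 12, 8] and of the flow approach [15]. These theories do not give estimates uniform in $\varepsilon$. Berglund and Bruned [5] estimated the BPHZ counterterms of (1.1) as $\varepsilon\to0$. They asked how the dynamics behaves when $\delta$ and $\varepsilon$ tend to zero together, and described this question as out of reach because the number of symbols is unbounded.

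The same obstacle appears for critical SPDEs at weak coupling, with $\log(1/\delta)$ in place of $1/\varepsilon$. Most results there use either the Itô structure of the multiplicative heat equation [11] or a Gaussian invariant measure [10]. For equations with unboundedly many divergent diagrams, the closest works we know treat the linear four-dimensional Anderson model. Gabriel and Rosati [18] analyse it term by term, and Deng and Shen [14] solve it at sufficiently small coupling. Nonlinear equations and the full range of couplings are left open there.

We treat (1.1) on both sides of its transition. Throughout,
$$d\in\{1,2\},\qquad \varepsilon\searrow0,\qquad \theta=g\varepsilon\le1,\qquad 0<\delta\le\varepsilon^{2/\varepsilon}.$$
There is no lower bound on $\delta$, so the results also hold when $\delta\to0$ is taken first. Put
$$D=\frac{4d}3,\qquad \beta=\frac{8|\mathbb S^{d-1}|}{(2\pi)^d},\qquad S=\frac{|\mathbb S^d|}6\Big(\frac{\Gamma(2d/3)}{\Gamma(d/3)}\Big)^3,\qquad g_c=\frac SD\,e^{1-S\beta/D},$$
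$$f_g(\sigma)=S\Big(\frac{e^\sigma}g-\beta\Big)-D\sigma .$$
Numerically, $g_c\approx0.213$ for $d=1$ and $g_c\approx0.460$ for $d=2$. In both cases $S\beta<D$. Hence $S/D<g_c<1/\beta$, and $\min_{\sigma\ge0}f_g>0$ exactly when $g<g_c$.

Let $\tau(c)$ be the supremum of the existence times of (1.1) over smooth initial data. By comparison, it is approached by constant data tending to $-\infty$. There is a random threshold $E$ such that (1.1) has a solution on $[0,1]$ if $c>E$ and none if $c<E$. Uniform renormalisation requires that subtracting a deterministic constant make $E$ tight. Let $c_*$ be the median of $E$. Our results are the following.

1. For $g<g_c$, $E-c_*$ is tight. If $\nu\to\infty$ subexponentially in $1/\varepsilon$, then $\tau(c_*-\nu)\to0$, whereas
$$\varepsilon\log\tau(c_*+\nu)\to\min_{\sigma\ge0}f_g=\begin{cases}S(1/g-\beta),&g\le S/D,\\ D\log(g_c/g),&S/D\le g<g_c.\end{cases}$$
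See Theorem 7.1.

2. In the same range, the fluctuations converge to an Ornstein–Uhlenbeck process with friction $(1-\beta g)^{-1/8}$. See Theorem 7.2.

3. For $g>g_c$, no deterministic centring makes $E$ tight. Its fluctuations have size $\exp((2\rho\sigma_*+o(1))/\varepsilon)$, where $\sigma_*$ is the largest zero of $f_g$. Since $\sigma_*\to1-S\beta/D>0$ as $g\searrow g_c$, the transition is discontinuous. The result includes fixed $\theta$, which is the setting of [5, 6]. See Theorem 7.3.

These formulas have a simple explanation. The dimensionless noise intensity at length $\ell$ is $\vartheta(\ell)$, and the smaller scales renormalise it to the running coupling $\Theta(\ell)$, where
$$\vartheta(\ell)=\theta\ell^\varepsilon,\qquad Z(\ell)=\big(1-\beta\vartheta(\ell)/\varepsilon\big)^{-1/8},\qquad\Theta(\ell)=\vartheta(\ell)Z(\ell)^8.\tag{1.2}$$
An explosion nucleates in a space-time box of size $\ell$ with probability about $e^{-S/\Theta(\ell)}$, where $S$ is the energy of the Sobolev optimiser. There are $\ell^{-d-\rho}$ such boxes per unit time. For $\ell=e^{-\sigma/\varepsilon}$ the total rate is therefore about $e^{-f_g(\sigma)/\varepsilon}$. This heuristic is familiar in physics, from vacuum decay [2] and from Lifshitz tails near four dimensions [26].

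The proof replaces the model space by two positive functions, namely the responses of the linearised equation and of its adjoint to a constant force. Bounds on these weights make local observables Lipschitz in the noise. Concentration then gives homogenisation and (1.2). Finally, a violation of the bounds turns out to cost as much as an explosion, which closes a continuity argument.

Several ideas are borrowed. Convex duality for solvability is due to Baras and Pierre [4], regularity by compactness to Avellaneda and Lin [3], and the entropic drift to Föllmer [17]. The trapping argument below the Sobolev optimiser follows [20]. Malliavin derivatives replace diagrams as in [23]. Homogenisation of symmetric stable-like operators with degenerate weights is studied in [13].

The restriction $d\le2$ ensures $\rho<1$, which Section 3 needs. We do not treat $g=g_c$, and we do not compare $c_*$ with the BPHZ constant.

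Section 2 introduces the threshold and the bounds to be propagated. Sections 3 and 4 are deterministic and concern the linearised equation and the limit equation. Section 5 derives the running coupling, Section 6 estimates nucleation probabilities, and Section 7 proves the main theorems.

**Notations:** We write $Aw(x)=(-\Delta)^{\rho/2}w(x)=\int_{\mathbb R^d}J(x-y)(w(x)-w(y))\,dy$, where $J(y)$ is a constant multiple of $|y|^{-d-\rho}$. Also $L=\partial_t+A$ and $L^*=-\partial_t+A$.

A *box* of size $\ell$ is a translate of $B_\ell=[-\ell^\rho,\ell^\rho]\times[-\ell,\ell]^d$, and $RB$ is the concentric box of size $R\ell$. The average over $B$ is $\langle\cdot\rangle_B$, and $\|w\|_{r,B}=\langle|w|^r\rangle_B^{1/r}$. We fix
$$p=1000,\qquad q=5/2,\qquad\gamma=d/60,\qquad\kappa=(d+\rho)/p\le\gamma/10 .$$

We argue along arbitrary sequences $\varepsilon\to0$, on which all parameters may depend, and we pass to subsequences freely. Conclusions valid for every sequence are thus uniform. "W.h.p." means with probability tending to one.

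## 2 The Solvability Threshold

### 2.1 Convexity

For a compact time interval $I$, set
$$E(I)=\inf_{u\in C^\infty(I\times\mathbb T^d)}\max\,(u^2+\zeta-Lu),\qquad E=E([0,1]).$$

**Lemma 2.1.** *$E(I)$ is finite, convex and nondecreasing in $\zeta$. Equation (1.1) has a smooth solution on $I$ if $c>E(I)$, and none if $c<E(I)$. If $I$ is a union of intervals $I_i$ of length $2t$, with consecutive ones overlapping by $t$, then*
$$\max_iE(I_i)\le E(I)\le\max_iE(I_i)+Ct^{-2}.$$

*Proof.* Finiteness follows from $\iint\chi^2(u^2-Lu)\ge-\int\chi'^2$ for $\chi\in C_c^\infty(I)$. The functional is jointly convex in $(u,\zeta)$ and monotone in $\zeta$. If $c>E(I)$, there is a supersolution. The solution with the same initial value stays between it and the solution of the linear equation, so it exists on $I$. The converse is immediate.

For $u=\chi(t)u_1+(1-\chi(t))u_2$, the expression $u^2-Lu$ differs from the corresponding convex combination by
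$$-\chi(1-\chi)(u_1-u_2)^2-\chi'(u_1-u_2)\le\frac{\chi'^2}{4\chi(1-\chi)} .$$
On each overlap, take for $\chi$ the squared sine of a smooth step. ∎

### 2.2 Stable Periodic Solutions

Until Section 7, the noise lives on $\mathbb X=(\mathbb R/T\mathbb Z)\times\mathbb T^d$, and functions on $\mathbb X$ are extended periodically. Under assumption (A) below, this does not change the law of $\zeta$ on time intervals of length $T/2$. Define $E^{\rm per}$ as above with periodic $u$, so that $E^{\rm per}\ge E(I)$.

**Lemma 2.2.** *Equation (1.1) has a smooth periodic solution for which $\mathcal R=(L-2u)^{-1}$ exists and preserves positivity if and only if $c>E^{\rm per}$. This stable solution is unique, and it is smooth and convex as a function of $\zeta-c$. For two forcings with difference $h=\zeta-\zeta'$,*
$$\mathcal R'h\le u-u'\le\mathcal Rh.\tag{2.1}$$

*Proof.* If $c>E^{\rm per}$, there is a strict periodic supersolution $\bar u$. Large negative constants are subsolutions, so monotone iteration gives a solution $u\le\bar u$. Then $(L-2u)(\bar u-u)>0$. Hence $\bar u-u>0$, and the maximum principle and the Fredholm alternative give a positive inverse. Conversely, for a stable solution $u$, the function $u+s\mathcal R1$ is a strict supersolution for small $s>0$.

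The difference $v=u-u'$ satisfies $(L-2u')v=h+v^2$ and $(L-2u)v=h-v^2$. This proves (2.1), hence uniqueness and convexity. Smoothness follows from the implicit function theorem. ∎

Our two weights are $\Phi=\mathcal R1$ and $\Phi^*=\mathcal R^*1$. They are positive, increase with $\zeta-c$, and have the same average over $\mathbb X$. We have $(L-2u)(\Phi w)=\Phi\mathcal Aw+w$, where
$$\mathcal Aw(t,x)=\partial_tw+\int J(x-y)\frac{\Phi(t,y)}{\Phi(t,x)}\big(w(t,x)-w(t,y)\big)dy .$$
Every definition and estimate for $\Phi$ below has a time-reversed counterpart for $\Phi^*$. It is always understood to be included.

### 2.3 The Good Set

Fix a small $\eta>0$. We choose a correlation length $\ell_0$ and a period $T$ such that
$$\begin{gathered}\delta/\varepsilon\le\ell_0\to0,\qquad\ell_0^\rho/T\to0,\qquad\beta\vartheta(\ell_0)\le(1-\eta)\varepsilon,\\ \Theta(\ell)\log(T\ell^{-d-\rho})\le S-\eta\quad\text{for all }\ell\le\ell_0.\end{gathered}\tag{A}$$
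These conditions persist when $\theta$ is decreased.

We take $c=c_0$, the median of $\inf\{c>E^{\rm per}:\langle\Phi\rangle_{\mathbb X}\le\ell_0^\rho\}$. This variable is finite, because $u\le-\sqrt{c-\max\zeta}$ for large $c$. It is monotone in $\zeta$ and commutes with adding constants, so it is $1$-Lipschitz in the supremum norm. The zero mode of $\zeta$ is an independent Gaussian, so the variable has a positive density for $\theta>0$. Thus $c_0$ is unique and continuous in $\theta\ge0$.

Let $M,\eta_0,\Lambda$ be constants, to be chosen in this order depending only on $d$ and $\eta$. Consider the following conditions on a box $B$ of size $\ell\le\ell_0$.

**(G1)** $\|\Phi\|_{p,B}\|\Phi^{-1}\|_{p,B}\le M$. If $\ell=\ell_0$, then also $\|(\Phi/\ell_0^\rho)^{\pm1}\|_{p,B}\le M^{1/2}$.

**(G2)** Every smooth $w$ on $\mathbb X$ satisfies
$$\|w\|_{q,B}\le\eta_0\sup_{R\ge1}R^{-\gamma}\|w\|_{q,RB}+\Lambda^3\ell^\rho\|f\|_{7/4,\Lambda B}$$
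in each of the following two cases:

- (a) $\ell\le\ell_0/\Lambda$, $\langle w\rangle_B=0$ and $f=\mathcal Aw$;
- (b) $\ell=\ell_0$ and $f=\mathcal Aw+w/\Phi$.

Let $\Psi_B$ be the supremum of the ratios of left side to right side in these inequalities. Put $\Psi=\sup_B\Psi_B$, with $\Psi=\infty$ if $c_0\le E^{\rm per}$. The *good set* $\mathcal G=\{\Psi\le1\}$ is translation invariant.

**Lemma 2.3.** *As a function of $\zeta-c_0\in C^\infty(\mathbb X)$, $\Psi$ is continuous on $\{c_0>E^{\rm per}\}$, and $\mathcal G$ is closed.*

*Proof.* A small change of the forcing multiplies $\Phi$ by $1+o(1)$. It changes $\Phi(t,y)/\Phi(t,x)$ by $o(1)\min(|x-y|,1)$. The right side of (G2) therefore changes by at most $o(1)$ times its first term, uniformly in $B$ and $w$.

Now consider a convergent sequence in $\mathcal G$. The solutions are bounded below by the maximum principle. By (2.1), applied with a large counterterm, they are at most $C\Phi$. So they are bounded in $L^p$, and then in every $C^k$ by parabolic regularity. A limit has a positive solution of $(L-2u)\Phi=1$, and is therefore stable. ∎

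## 3 The Linearised Equation

### 3.1 Compactness and Homogenisation

To *rescale* at a box $B$ of size $\ell\le\ell_0$, map $B$ to $B_1$, multiply $u$ by $\ell^\rho$, and multiply forcings by $\ell^{2\rho}$. The equation keeps its form, with $\theta$ replaced by $\vartheta=\vartheta(\ell)$. The $L^2$ norm of a forcing, always taken over one period, is multiplied by $\ell^{\varepsilon/2}$. All periods tend to infinity. We denote the rescaled mollifier by $\varrho$ and put
$$a=\frac{\Phi}{\langle\Phi\rangle_B},\qquad b=\frac{\Phi^*}{\langle\Phi^*\rangle_B},\qquad m=\frac{\ell^\rho}{\langle\Phi\rangle_B},\qquad m^*=\frac{\ell^\rho}{\langle\Phi^*\rangle_B}.$$
Then $(L-2u)a=m$ and $(L^*-2u)b=m^*$.

In this subsection we assume only (G1), on all boxes. By covering, its first inequality holds with constant $2M$ on boxes of every size. Comparing $B$ with $RB$ gives
$$\|a^{\pm1}\|_{p,B_R}+\|b^{\pm1}\|_{p,B_R}\le C_MR^\kappa\quad(R\ge1),\qquad m+m^*\le C_M(\ell/\ell_0)^{\rho-\kappa}.\tag{3.1}$$
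Since $a^p$ and $b^p$ are $A_2$ weights, the reverse Hölder inequality [25] gives the same bounds for an exponent slightly larger than $p$.

Let $\varpi(x)=(1+|x|^2)^{-(d+\rho)/2}$, and let $L^r_\varpi$ be $L^r(\varpi\,dx\,dt)$, locally in time. Summation over dyadic annuli shows that
$$\|w\|_{s,B_R}\le R^\alpha\ \ (R\ge1),\quad r\le s,\quad r(\alpha+\rho/s)<\rho\quad\Longrightarrow\quad\|w\|_{L^r_\varpi}\le C.\tag{3.2}$$
In particular, $a^{\pm1}$ and $b^{\pm1}$ are bounded in $L^{100}_\varpi$. Define
$$\mathcal D\varphi:=(L^*-2u)(b\varphi)=m^*\varphi-b\,\partial_t\varphi+\int J(x-y)b(y)\big(\varphi(x)-\varphi(y)\big)dy .$$
Suppose $|\varphi|+|\partial_t\varphi|+|\nabla\varphi|\le C\varpi$. Because $\rho<1$, the symmetric kernel $J(x-y)|\varphi(x)-\varphi(y)|$ has $y$-integral at most $C\varpi(x)$. By Schur's test, $\mathcal D\varphi/\varpi$ is bounded in $L^{100}_\varpi$. Integration by parts gives
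$$\frac d{dt}\int ab\varphi w\,dx=\int\big(ab\varphi\,\mathcal Aw+mb\varphi w-aw\,\mathcal D\varphi\big)dx.\tag{3.3}$$

**Lemma 3.1.** *(i) Suppose $\|w\|_{q,B_R}\le R^\gamma$ for all $R\ge1$, and $\|\mathcal Aw\|_{7/4,B_{2R_0}}\le1$ for some $R_0\ge1$. Then*
$$\sup_{|t|\le R_0^\rho}\int_{|x|\le R_0}abw^2dx+\|w\|_{13/5,B_{R_0}}\le C(M,R_0).$$
*(ii) On an open time interval, let $w$ be bounded in $L^{3/2}_\varpi$ and let $ab\,\mathcal Aw$ be bounded in $L^1_{\rm loc}$. Then a subsequence of $w$ converges locally in measure.*

*Proof.* For a smooth function $P$, put
$$\Upsilon_P=P(w(y))-P(w(x))-P'(w(x))(w(y)-w(x)).$$
Then $\mathcal AP(w)=P'(w)\mathcal Aw-\int J\frac{a(y)}{a(x)}\Upsilon_P\,dy$. For convex $P\ge0$ and $0\le\varphi\in C_c^\infty$, (3.3) yields
$$\begin{aligned}\sup_t\int ab\varphi P(w)&+\iiint\varphi(x)b(x)a(y)J\,\Upsilon_P\\&\le2\iint\Big(ab\varphi|P'(w)\mathcal Aw|+(mb\varphi+a|\mathcal D\varphi|)P(w)\Big).\end{aligned}\tag{3.4}$$
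Let $1/r=1/2+1/p$ and $\alpha<d/6$. If $\Upsilon_P\ge C^{-1}|v(x)-v(y)|^2$, then Hölder's inequality and (3.1) show that the triple integral controls the local $L^r_tW^{\alpha,r}_x$ seminorm of $v$.

For (i), take $P(w)=w^2$. The right side of (3.4) is bounded, since $2/5+4/7+2/p<1$ and $w$ is bounded in $L^{2.1}_\varpi$ by (3.2). Hence $w$ is locally bounded in $L^p_tL^r_x\cap L^r_tW^{\alpha,r}_x$. Apply the Sobolev embedding and interpolate with weights $1/4$ and $3/4$. This bounds $w$ in $L^s_{\rm loc}$ whenever $1/s>3/8+1/p$, which includes $s=13/5$.

For (ii), take $P(w)=\sqrt{1+w^2}$ and $v=P'(w)$. The right side of (3.4) is again bounded. Moreover, $|v(x)-v(y)|^2\le2\Upsilon_P$ and $|\Upsilon_{P'}|\le3\Upsilon_P$.

Divide space into cubes of side $s$. On each cube replace $v$ by $\int ab\varphi v\,dx/\int ab\varphi\,dx$, where $\varphi(x)$ is a bump adapted to the cube. The spatial regularity of $v$ bounds the error in $L^1_{\rm loc}$ by $Cs^\alpha$. For fixed $s$, numerator and denominator have locally bounded variation in time, by (3.3) and (3.4). The reciprocal of the denominator is locally bounded in $L^{p/2}$. Hence $v$ is precompact in $L^1_{\rm loc}$, and the $L^{3/2}$ bound gives the claim for $w$. ∎

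A sequence of rescaled configurations is called *flat* if the following three properties hold.

- **(F1)** For $(i,j)\in\{(1,0),(0,1),(1,1),(2,1),(0,2),(\pm p,0),(0,\pm p)\}$, the function $a^ib^j$ converges weakly in $L^1_{\rm loc}$ to a constant $y_{ij}$. Necessarily $y_{10}=y_{01}=1$.
- **(F2)** For $\varphi\in C_c(\mathbb R^d)$, the spatial convolutions $\varphi*a$ and $\varphi*b$ tend to $\int\varphi$ locally in measure.
- **(F3)** $m$, $m^*$ and $(\ell/\ell_0)^\rho$ have a common limit $\mu$.

We then write $Z=y_{11}$, $\lambda=y_{21}$ and $\bar L=Z\partial_t+A+\mu$, where $A$ now has order $d/3$.

**Lemma 3.2.** *Along a flat sequence, let $w$ be bounded in $L^{3/2}_\varpi$, and let $f=b(L-2u)(aw)$ be bounded in $L^1_{\rm loc}$. Then a subsequence of $w$ converges locally in measure to some $\bar w$, and $f\to\bar L\bar w$ in distributions.*

*Proof.* Since $ab\,\mathcal Aw=f-mbw$, Lemma 3.1(ii) applies. We have $\iint f\varphi=\iint aw\,\mathcal D\varphi$. Discarding very short and very long jumps, we see from (F2) and (F3) that $\mathcal D\varphi+b\,\partial_t\varphi\to(A+\mu)\varphi$ in measure.

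By Egorov's theorem, a weakly convergent sequence can be multiplied by one converging in measure, provided the products are uniformly integrable. Thus $aw\rightharpoonup\bar w$ and $abw\rightharpoonup Z\bar w$. The weighted bounds control the tails, and we may pass to the limit. ∎

### 3.2 Dependence on the Noise

Constants $C_M$ depend only on $M$ and $d$. Constants $C$ may also depend on $\Lambda$.

**Lemma 3.3.** *If $\eta_0$ is small enough in terms of $M$, the following holds on $\mathcal G$. Let $\mathcal Aw+w/\Phi=f$. Let $N(B)>0$ be defined for boxes of size $\ell\le\ell_0$, with*
$$\ell^\rho\|f\|_{7/4,B}\le CN(B),\qquad N(RB)\le C_MR^{\gamma/2}N(B)\quad(1\le R\le\ell_0/\ell).$$
*Assume that $N$ varies by at most a factor $C_M$ among boxes of size $\ell_0$. Then, for $R\ge1$,*
$$\|w-\langle w\rangle_B\|_{q,RB}\le CR^{\gamma/2}N(B),\qquad|\langle w\rangle_B|\le C\!\!\sum_{1\le2^k\le\ell_0/\ell}\!\!N(2^kB)\le C\Big(\frac{\ell_0}\ell\Big)^{\gamma/2}N(B).$$

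*Proof.* Take the supremum over $B$ in (G2b) and absorb the first term. This gives $\|w\|_{q,B}\le CN(B)$ at size $\ell_0$.

Let $X=\sup_B\|w-\langle w\rangle_B\|_{q,B}/N(B)$, which is finite because $w$ is smooth. Telescoping over dyadic dilates of $B$ gives both conclusions with $C_MX+C$ in place of $C$. Insert them in (G2a), and use (3.1) for the term $w/\Phi$. We obtain
$$\frac{\|w-\langle w\rangle_B\|_{q,B}}{N(B)}\le\Big(\eta_0C_M+C(\ell/\ell_0)^{\rho/2}\Big)X+C .$$
Choose $\eta_0C_M\le1/4$. The bracket is then at most $1/2$ when $\ell/\ell_0$ is below a fixed constant. For the other boxes, the bound at size $\ell_0$ controls the left side. Thus $X\le C$. ∎

**Proposition 3.4.** *Let $\zeta,\zeta'\in\mathcal G$. Rescale at a box of size $\ell\le\ell_0$, and let $h$ be the rescaled difference $\zeta-\zeta'$.*

1. *For every smooth $f$ and every box $B'$ of size $s\le\ell_0/\ell$, we have $\|\mathcal Rf\|_{12/5,B'}\le Cs^{\varepsilon/2-\rho}\|f\|_2$.*
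2. *For all $r,R<\infty$, we have $\|\log(a/a')\|_{r,B_R}\le C_{r,R}\|h\|_2$. If $\ell\ge\ell_0/R$, then also $|\log(m/m')|\le C_R\|h\|_2$.*
3. *For $\varphi\in C_c(\mathbb R^d)$,*
$$\Big|\int(a-a')(0,x)\varphi(x)\,dx\Big|\le C_\varphi\|h\|_2\Big(\int_{\operatorname{supp}\varphi}\frac{a'}{b'}(0,x)\,dx\Big)^{1/2}.$$

*Proof.* We work first in the original variables. Apply Lemma 3.3 to $w=\mathcal Rf/\Phi$, with $N(B)=\ell^{\varepsilon/2-\rho}\|f\|_2/\langle\Phi\rangle_B$. By (3.1), $N(2^kB)$ decays geometrically, so $\|w\|_{q,B}\le CN(B)$. Hölder's inequality gives the first claim.

Next let $v=u-u'$ and $\phi=\Phi/\Phi'$. Then
$$(\mathcal A'+1/\Phi')(\phi-1)=2v\phi .$$
By (2.1) and the first claim, Lemma 3.3 applies with $N(B)=\ell^{\varepsilon/2}\|h\|_2\langle\Phi\rangle_B/\langle\Phi'\rangle_B$. Use $|\log x|\le|x-1|(1+1/x)$ and (G1). They show that the mean oscillation of $\log\phi$ on any box of size $\ell$ is at most $C\ell^{\varepsilon/2}\|h\|_2$. At size $\ell_0$, the same bound holds for $\langle|\log\phi|\rangle_B$. The John–Nirenberg inequality [25] extends these bounds to every $L^r$. Jensen's inequality controls the normalising constants:
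$$\langle a'\log\phi\rangle_B\le\log\frac{\langle\Phi\rangle_B}{\langle\Phi'\rangle_B}\le\langle a\log\phi\rangle_B .$$
This proves the second claim.

Finally, rescale. The function $w=a/a'-1$ is affine in $\phi$, and $\langle a'w\rangle_{B_1}=0$. Lemma 3.3 and the equation for $\phi$ give $\|w\|_{q,B_R}\le CR^\gamma\|h\|_2$ and $\|\mathcal A'w\|_{7/4,B_R}\le C_R\|h\|_2$. Lemma 3.1(i) and the Cauchy–Schwarz inequality give the third claim. ∎

## 4 The Limit Equation

The limit equation has $\rho=d/3$ and is posed on $\mathbb R^{1+d}$. It reads
$$\bar Lw=\lambda w^2+h,\qquad\text{with cost}\quad\mathcal C(h)=\frac{\lambda^2}{4Z}\|h\|_2^2.\tag{4.1}$$
In the next three proofs we reduce to $Z=\lambda=1$ by rescaling time and $w$. Constants are uniform for $Z,\lambda$ in compact subsets of $(0,\infty)$.

Let $\bar G$ be the causal inverse of $\bar L$, and put $|z|=|t|^{1/\rho}+|x|$. The kernel of $e^{-tA}$ is comparable to $t|z|^{-d-\rho}$. Its time derivative is $O(|z|^{-d-\rho})$ and its gradient is $O(|z|^{-d-1})$. In particular, $\bar G:L^r\to L^s$ is bounded for $1/r-1/s=1/4$ and $1<r<4$.

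We shall use the following *splitting argument*. Suppose $f\mapsto\bar G(Vf)$ has norm at most $C\|V\|_4$ on a Banach lattice of functions. Divide time into finitely many slabs on each of which $C\|V\|_4\le1/2$. By causality, the Neumann series of this operator converges, with a bound depending only on $C\|V\|_4$.

### 4.1 The Energy Barrier

Lieb's sharp Sobolev inequality [22] states that $\mathsf s\|w\|_3^2\le\langle w,Aw\rangle$, where $\mathsf s^3=6S$. Equality holds for a positive multiple $W$ of $(1+|x|^2)^{-d/3}$, which satisfies $AW=W^2$ and $\|W\|_3=\mathsf s$.

**Lemma 4.1.** *(i) If $\mathcal C(h)\le S-\eta/4$, there is a continuous path $(w_s)_{0\le s\le1}$ in $L^4$ with $w_0=0$, $w_s=\bar G(\lambda w_s^2+sh)$ and $\|w_s\|_4\le C_\eta$. The bound is uniform in $\mu\ge0$.*

*(ii) Let $\mu=0$ and $\eta'>0$. There is $0\le h\in C_c^\infty$ with $\mathcal C(h)\le S+\eta'$ such that $\bar Lw\ge\lambda w^2+h$ has no solution $w\in L^{3/2}_\varpi$ on some bounded time interval.*

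*Proof.* (i) By splitting, the linearisation at any $w\in L^4$ is invertible, with a bound in terms of $\|w\|_4$. So it suffices to bound every $L^4$ solution.

Such a solution has $\partial_tw,(A+\mu)w\in L^2$. It is continuous in the energy space and vanishes there as $t\to-\infty$. Put
$$H=\tfrac12\langle w,(A+\mu)w\rangle-\tfrac13\int w^3,\qquad e=(A+\mu)w-w^2 .$$
Then $\dot H=\langle e,h-e\rangle$. For small $\alpha=\alpha(\eta)>0$, this gives
$$H(t)+\alpha\int_{-\infty}^t\|e\|_2^2\le\frac{\|h\|_2^2}{4(1-\alpha)}\le S-\frac\eta8 .$$
Also $H\ge\frac{\mathsf s}2\|w\|_3^2-\frac13\|w\|_3^3$, and the right side equals $S$ when $\|w\|_3=\mathsf s$. By continuity, $\|w(t)\|_3\le(1-\alpha')\mathsf s$ for all $t$, with $\alpha'=\alpha'(\eta)>0$. Hence $H\ge0$ and $\iint e^2\le C_\eta$.

We claim that $\|w(t)\|_6\le C_\eta\|e(t)\|_2$ for almost every $t$. Put $f=A^{-1}|e|$ and $\mathcal Tv=A^{-1}(|w|v)$. Then $|w|\le\mathcal T|w|+f$ and $\|f\|_6\le C\|e\|_2$. The operator $\mathcal T$ has norm at most $1-\alpha'$ on $L^3$ and is bounded on $L^6$. By interpolation, it is a uniform contraction on $L^r$ for some $r\in(3,4)$.

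If $f=0$, then $w=0$. Otherwise, the scaling that preserves $L^3$ lets us assume $\|f\|_6=1$. From $|w|\le\mathcal T|w|+\min(f,|w|)$ we get $\|w\|_r\le C_\eta$. Therefore
$$\|w\|_6\le C\|w\|_4^2+1\le C_\eta\|w\|_6^{\varsigma}+1$$
with $\varsigma<1$, because $r>3$. This proves the claim. Now $\|w\|_4^4\le\|w\|_3^2\|w\|_6^2$, and integration in time gives (i).

(ii) Solve $\dot v=-Av+v^2$ with $v(0)=(1-\alpha)W$, so that $0\le v\le W$. The function $\varphi=-\dot v$ solves $\dot\varphi=-A\varphi+2v\varphi$ with $\varphi(0)=\alpha(1-\alpha)W^2$. So $\varphi$ is positive. It is $O(\varpi)$, together with its first derivatives, locally in time.

The solution $v$ decreases to a stationary solution of $L^3$ norm less than $\mathsf s$, which must be zero. Since $\int\varphi\,dx+\int v^2dx$ is conserved, we obtain
$$\iint\varphi^2=H(v(0)),\qquad\iint v^2\varphi=\tfrac13\int v(0)^3\le2S,\qquad\sup_t\int\varphi\,dx\le C .$$
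Moreover, $\int\varphi\,dx=O(\alpha)$ for $t\le1$. Let the cutoff $\chi$ rise from $0$ to $1$ on $[0,1]$ and fall to $0$ on $[R,2R]$. Put $\psi(t)=(\chi^2\varphi)(-t)$. As $R\to\infty$ and then $\alpha\to0$,
$$\|\psi\|_2^2\to S,\qquad\iint\frac{(L^*\psi)^2}{4\psi}=\iint(\chi'+\chi v)^2\varphi\le2S+o(1).$$
A supersolution may be tested against $\psi$, by spatial truncation and dominated convergence. This gives
$$\langle h,\psi\rangle\le\iint(wL^*\psi-w^2\psi)\le2S+o(1).$$
The inequality fails if $h$ is close in $L^2$ to $(2+\eta'')\psi$ with $\eta''>0$ fixed. For small $\eta''$, such an $h$ has cost at most $S+\eta'$. ∎

### 4.2 Liouville and Harnack Properties

Let $V\in L^4(\mathbb R^{1+d})$, and put $\|f\|_*=\sup_{R\ge1}R^{-2\gamma}\|f\|_{2,B_R}$.

**Lemma 4.2.** *The solutions of $\bar Lf=Vf$ with $\|f\|_*<\infty$ form a space of dimension zero if $\mu>0$, and of dimension at most one if $\mu=0$.*

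*Proof.* First let $V=0$ on a half-space $\{t<t_0\}$. Write $f(t)=e^{-(t-s)(A+\mu)}f(s)$ and average over $s\asymp-R^\rho$. Since $2\gamma<\rho/2$, the kernel bounds show, as $R\to\infty$, that $f$ is constant on the half-space. It is zero if $\mu>0$.

Now let $\mu>0$ and let $V$ be general. Then $\bar G(z)\le C_\mu|z|^{-d-\rho}$ at large distances. Use this for distant sources, and $\bar G:L^{4/3}\to L^2$ for nearby ones. We get $\|\bar G(Vf)\|_*\le C_\mu\|V\|_4\|f\|_*$. Hence $f=\bar G(Vf)$, and splitting gives $f=0$. The same operator bound holds for $\mu=0$ on bounded time intervals.

For $\mu=0$, use the subtracted kernel $\bar G_0(z,z')=\bar G(z-z')-\langle\bar G(\cdot-z')\rangle_{B_1}$. We have $r^{-d}\int_{B_r}|Vf|\le Cr^{2\gamma}\|V\|_4\|f\|_*$ for $r\ge1$. Also $|\bar G_0(z,z')|\le C(R/r)^\rho r^{-d}$ for $z\in B_R$ and $|z'|\asymp r\gg R$. Dyadic summation gives
$$\|\bar G_0(Vf)\|_*\le C\|V\|_4\|f\|_* .$$

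Choose slabs on which $C\|V\|_4\le1/2$. By translation we may assume that $B_1$ lies in the first slab. Suppose $\langle f\rangle_{B_1}=0$. On the first slab, the case $V=0$ gives $f=\bar G_0(Vf)$, so $f=0$ there. The same argument applies successively to the other slabs. Thus $f\mapsto\langle f\rangle_{B_1}$ is injective. ∎

**Lemma 4.3.** *Let $\mu\le1$, and let $\phi>0$ solve $\bar L\phi=V\phi+m$ with a constant $m\ge0$. Suppose $\|\phi\|_{p,B}\|\phi^{-1}\|_{p,B}\le2M$ on all boxes. Then, on boxes of size at most one,*
$$\|\phi\|_{p,B}\|\phi^{-1}\|_{p,B}\le C(\|V\|_4)\,M^{8/p}.$$
*If $\mu=1$, then $\|(\phi/m)^{\pm1}\|_{p,B}\le C(\|V\|_4)$ on boxes of size one.*

*Proof.* By scaling and translation we take $B=B_1$. Let $\mathcal P_s^V$ be the propagator of $\partial_t+A-V$ from time $s$. By splitting, the function $U=\int_{-3}^t\mathcal P_s^{p|V|}1\,ds$ satisfies $\|U\|_{1,B_1}\le C(\|V\|_4)$. Splitting also allows us to iterate Duhamel's formula, which justifies the Feynman–Kac representation
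$$\phi=\mathcal P_s^{V-\mu}\phi_s+m\int_s^t\mathcal P^{V-\mu}_{s'}1\,ds'$$
for almost every $s$. Here $\phi_s=\phi(s,\cdot)$.

Write $|\cdot|_r$ for the $L^r$ norm under the probability measure proportional to $\varpi\,dx$. By the argument for (3.1), by (3.2) and by Markov's inequality, we can choose $s\in[-3,-2]$ with
$$\|\mathcal P_s^{p|V|}1\|_{1,B_1}\le C(\|V\|_4),\qquad|\phi_s|_2\,|\phi_s^{-1}|_2\le CM^2.$$
The free kernel from time $s$ to a point of $B_1$ is comparable to $\varpi$. Hölder's inequality in the Feynman–Kac formula, and Jensen's inequality in the time integral, therefore give
$$U_1^{-1}\big(m+|\phi_s|_{p/(p+1)}\big)\le\phi\le U_1\big(m+|\phi_s|_{p/(p-1)}\big)\quad\text{on }B_1,$$
where $U_1=C(U+\mathcal P_s^{p|V|}1)^{1/p}$. By interpolation, the ratio of the two brackets is at most $(|\phi_s|_2|\phi_s^{-1}|_2)^{4/p}$. This proves the first bound.

For $\mu=1$, Lemma 4.2 gives $m>0$ and $\phi/m=\int_0^\infty e^{-r}\mathcal P^V_{t-r}1\,dr$. By Jensen's inequality, $(\phi/m)^{\pm p}\le\int_0^\infty e^{-r}\mathcal P^{p|V|}_{t-r}1\,dr$. Splitting bounds the last function in $\|\cdot\|_*$. ∎

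### 4.3 Improvement of the Bounds

Put $e(i,j)=i(i-1)+j(j-1)+ij$. A box is *near* $B$ if its centre lies in $B$ and its size is between one half and one times that of $B$.

**Proposition 4.4.** *The constants $M,\eta_0,\Lambda$ can be chosen so that the following holds. Let $\zeta,\zeta'\in\mathcal G$ be rescaled at boxes of size at most $\ell_0$. Assume that:*

- *$\zeta'$ is flat, with $y_{ij}=Z^{e(i,j)}$ and $1\le Z\le\eta^{-1/8}$;*
- *$h=\zeta-\zeta'$ is bounded in $L^2$, and $b'h\rightharpoonup\bar h$ with $\mathcal C(\bar h)\le S-\eta/4$.*

*Then eventually $\Psi_{B'}(\zeta)<1/2$ for all $B'$ near $B_1$. Moreover, $\Psi\le1/2$ if $\theta=0$ and $\varepsilon$ is small.*

*Proof. Step 1: the limit of the solutions.* Let $M$ and $\Lambda$ be arbitrary, with $\eta_0$ as in Lemma 3.3. We show that
$$(u-u')/a'\to w\ \text{ in }L^2_{\rm loc},\qquad\|w\|_4+\|\bar Lw\|_2\le C_\eta.\tag{4.2}$$

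By convexity, the forcing $\zeta'+sh$ has a stable solution $u_s$ for $0\le s\le1$, and $\mathcal R'h\le\partial_su_s\le\mathcal Rh$. So Proposition 3.4(1) controls $u_s-u_{s'}$, even if the segment leaves $\mathcal G$. The functions $v_s=(u_s-u')/a'$ are bounded in $L^{9/4}_{\rm loc}\cap L^{3/2}_\varpi$, and
$$b'(L-2u')(a'v_s)=a'^2b'v_s^2+sb'h .$$
By Lemma 3.2, they converge in $L^2_{\rm loc}$ to solutions $\bar v_s$ of $\bar L\bar v_s=\lambda\bar v_s^2+s\bar h$. Also $u_s-u'\rightharpoonup\bar v_s$. Hence $s\mapsto\bar v_s$ is Lipschitz in the Morrey norm
$$\|v\|_{\mathcal M}=\sup\{r^\rho\|v\|_{12/5,B}:B\text{ of size }r,\ \mu r^\rho<1\}\le C\|v\|_4 .$$

The parabolic form of Adams' inequality [1] states that $\|\bar G(v_1v_2)\|_{\mathcal M}\le C\|v_1\|_{\mathcal M}\|v_2\|_{\mathcal M}$. By Lemma 4.2, $\bar L$ is injective on $\mathcal M$. Take $w_s$ from Lemma 4.1(i). The difference $\Delta_s=\bar v_s-w_s$ then solves
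$$\Delta_s=\lambda\bar G\big((2w_s+\Delta_s)\Delta_s\big).$$
By splitting, $\Delta_s=0$ whenever $\|\Delta_s\|_{\mathcal M}$ is below a fixed constant. Since $\Delta_0=0$, continuity gives $\Delta_1=0$. This proves (4.2).

The remaining steps use only (G1), flatness and (4.2). They therefore also apply when $\theta=0$, where $\Phi=\Phi^*=\ell_0^\rho$.

*Step 2: choice of $M$.* Put $\phi=a/a'$. Then
$$b'(L-2u')(a'\phi)=2a'^2b'v_1\phi+mb' .$$
By Lemma 3.2, $\phi$ converges in measure to a positive solution $\bar\phi$ of $\bar L\bar\phi=V\bar\phi+\bar m$. Here $V=2\lambda w$ and $\bar m=\lim m$. The functions $a^{\pm p}$ are uniformly integrable, so
$$\langle a^{\pm p}\rangle_B\to y_{\pm p,0}\langle\bar\phi^{\pm p}\rangle_B$$
on every box. Since $y_{\pm p,0}\ge1$, Lemma 4.3 applies to $\bar\phi$. The left sides of (G1) are thus asymptotically at most $C_\eta M^{8/p}$ and $C_\eta$. We fix $M$ so large that these numbers are smaller than $M/2$ and $M^{1/2}/2$. This also fixes $\eta_0$.

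*Step 3: choice of $\Lambda$.* Suppose no $\Lambda$ works for all sequences satisfying (G1), flatness and (4.2). The limits allowed in (4.2) form a compact set in $L^2_{\rm loc}$. A diagonal argument therefore gives one such sequence with $\Lambda\to\infty$, along which a ratio in (G2) is at least $1/2$ on a box $B'$ near $B_1$.

So there are functions $v$ with
$$\|v\|_{q,B'}=1,\qquad\|v\|_{q,RB'}\le3R^\gamma/\eta_0\quad(R\ge1),$$
whose sources $f$ tend to zero in $L^{7/4}_{\rm loc}$. By Lemma 3.1, $v\to\bar v$ in $L^q_{\rm loc}$, so $\bar v\neq0$. Apply Lemma 3.2 to $\phi v$, using
$$(L-2u')(av)=2(u-u')av+a\mathcal Av+mv .$$
We obtain $\bar L(\bar\phi\bar v)=V\bar\phi\bar v$.

In case (b), $\mu=1$, and Lemma 4.2 gives $\bar v=0$. In case (a), $\mu=\bar m=0$, and Lemma 4.2 shows that $\bar v$ is constant. Its mean over a box vanishes, so again $\bar v=0$. Both cases are contradictory. ∎

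## 5 The Running Coupling

In this section we assume (A), $\theta>0$ and $\mathbb P(\mathcal G)\to1$. Expectations $\mathbb E_{\mathcal G}$ are conditioned on $\mathcal G$, and are translation invariant.

Consider a function on a set of positive probability that is $C\sqrt\vartheta$-Lipschitz under $L^2$ shifts of $\xi$. It extends to the whole space with the same constant, by infimal convolution. The extension has sub-Gaussian fluctuations of order $\sqrt\vartheta$. Its Malliavin gradient $\nabla$ agrees almost everywhere on the set with that of the original function [7]. By Proposition 3.4, this applies on $\mathcal G$ to local averages of $u$ and of the products $a^ib^j$ in (F1).

### 5.1 Flatness

For $\ell=2^{-k}\le\ell_0$, let $Q$ be a rectangle with spatial sides $2^{-k}$ and time side $2^{-\lfloor\rho k\rfloor}$. Put
$$Y_{ij}(Q)=\frac{\langle\Phi^i\Phi^{*j}\rangle_Q}{\langle\Phi\rangle_Q^i\langle\Phi^*\rangle_Q^j},\qquad y_{ij}(\ell)=\mathbb E_{\mathcal G}Y_{ij}(Q).$$
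Let $\xi^s=s\xi+\sqrt{1-s^2}\,\tilde\xi$, where $\tilde\xi$ is an independent copy and $0\le s\le1$. Define $k_s(\ell)$ as $y_{11}(\ell)$, but for the two weights $\Phi^*(\xi)$ and $\Phi^*(\xi^s)$, conditioning on both noises being good. Put $K_s=\int_0^sk_{s'}ds'$. All the $y_{ij}$ and $k_s$ lie between $1/C_M$ and $C_M$. For fixed $\varepsilon$ they tend to $1$ as $\ell\to0$.

Divide $Q$ into rectangles $Q'$ of size $2^{-n}\ell$, and write "av" for the average over them. Let
$$X_{Q'}=\log\langle\Phi\rangle_{Q'}-\operatorname{av}\log\langle\Phi\rangle_{Q'},$$
and define $X^*_{Q'}$ likewise. These variables are bounded, centred under $\mathbb E_{\mathcal G}$, and of order $\sqrt\vartheta$. We have the exact recursion
$$Y_{ij}(Q)=\operatorname{av}\Big[Y_{ij}(Q')\frac{e^{iX+jX^*}}{(\operatorname{av}e^X)^i(\operatorname{av}e^{X^*})^j}\Big].$$
The standard deviation of $Y_{ij}(Q')$ is at most $C\sqrt\vartheta$, with $C$ independent of $n$. Taylor expansion and the Cauchy–Schwarz inequality give
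$$\begin{aligned}\log\frac{y_{ij}(\ell)}{y_{ij}(2^{-n}\ell)}={}&\operatorname{av}\mathbb E_{\mathcal G}\Big[\tfrac{i(i-1)}2X^2+ijXX^*+\tfrac{j(j-1)}2X^{*2}\Big]\\&+O\Big(\sqrt{\vartheta\operatorname{av}\mathbb E_{\mathcal G}(X^2+X^{*2})}\Big)+O_n(\vartheta^{3/2}).\end{aligned}\tag{5.1}$$
The same holds for $k_s$, with main term $X^*(\xi)X^*(\xi^s)$. In particular, one dyadic step changes each quantity by $O(\vartheta(\ell))$. Since $\delta^\varepsilon\le\varepsilon^2$, summation shows that all of them equal $1+O(\varepsilon)$ for $\ell\le\delta/\varepsilon$.

**Lemma 5.1.** *For any sequence of boxes of sizes $\ell\le\ell_0$, properties (F1)–(F3) hold in probability, with $y_{ij}=\lim y_{ij}(\ell)$, where $\ell$ is rounded to a dyadic number. Also $b(\xi)b(\xi^s)-k_s\rightharpoonup0$ in probability. If $\ell\ge\delta/\varepsilon$, then for $\varphi\in C_c^\infty$,*
$$\|\check\varrho*(b\varphi)-b\varphi\|_2\to0\quad\text{in probability},\qquad\check\varrho(z)=\varrho(-z).\tag{5.2}$$

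*Proof.* Fix $n$ and a bounded rescaled region. By concentration and stationarity, the averages of $a$ over the rectangles $Q'$ in this region are asymptotically equal. The same holds for $b$. By concentration and (5.1), $Y_{ij}(Q')-y_{ij}(\ell)\to0$. Let $n\to\infty$ and use uniform integrability. This proves (F1) and the statement about $k_s$.

For (F2), stationarity and (G1) give $\mathbb E_{\mathcal G}\int_{\operatorname{supp}\varphi}(a/b)(0,x)\,dx\le C$. By Proposition 3.4(3), $(\varphi*a)(0,0)$ is therefore $C_R\sqrt\vartheta$-Lipschitz on a set of conditional probability at least $1-C/R$. So it concentrates at a constant. By stationarity and (F1), the constant is the same at every point and equals $\int\varphi$.

If $\ell/\ell_0\to0$, then (F3) follows from (3.1). Otherwise $\langle\Phi\rangle_B/\ell_0^\rho$ is bounded, and it concentrates at a constant by Proposition 3.4(2). Its average over the translates of $B$ is $\langle\Phi\rangle_{\mathbb X}/\ell_0^\rho$. The choice of $c_0$ forces the constant to be $1$.

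Finally, $Y_{02}(Q)\ge1$, and its mean tends to $1$ at sizes of order $\delta/\varepsilon$. So $b$ is close in $L^2_{\rm loc}$ to its averages on rectangles much larger than the support of the mollifier. This gives (5.2). ∎

The convergences defining flatness are metrisable under (G1). Hence there are events of probability tending to one from which every choice of samples is a flat sequence.

### 5.2 The One-Loop Flow

Let $\chi_{Q'}=1_{Q'}/|Q'|-1_Q/|Q|$, in the limit of the rescaled variables. To three kinds of observables $F$ we attach kernels $\Gamma_F\in L^2$:
$$\textstyle\Gamma_{\iint\varphi u}=\bar G^*\varphi,\qquad\Gamma_{X_{Q'}}=2\lambda\bar G^*\bar G^*\chi_{Q'},\qquad\Gamma_{X^*_{Q'}}=2\lambda\bar G^*\bar G\chi_{Q'} .$$
The last two are used only when $\ell/\ell_0\to0$. They lie in $L^2$ because $\chi_{Q'}$ has mean zero, so that $\bar G\chi_{Q'}$ and $\bar G^*\chi_{Q'}$ lie in $L^{4/3}$.

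**Lemma 5.2.** *If $\ell\ge\delta/\varepsilon$, the Lipschitz extensions of any two of these observables satisfy*
$$\vartheta^{-1}\langle\nabla F(\xi),\nabla F'(\xi^s)\rangle-2k_s\langle\Gamma_F,\Gamma_{F'}\rangle\to0\quad\text{in }L^1(\mathbb P).$$

*Proof.* Take a flat sequence in $\mathcal G$, and perturb $\zeta$ in any direction $h$ with $\|h\|_2\le1$. We may assume $bh\rightharpoonup\bar h$, and then $\|\bar h\|_2^2\le y_{02}$. The derivative of $u$ is $\mathcal Rh=aw$. By Proposition 3.4(1) and Lemmas 3.2 and 4.2, $w\to\bar G\bar h$.

The derivative $\psi$ of $\log\Phi$ solves $(\mathcal A+m/a)\psi=2aw$. Lemma 3.3 gives
$$\|\psi-\langle\psi\rangle_{B_1}\|_{q,B_R}\le CR^{\gamma/2},\qquad m|\langle\psi\rangle_{B_1}|\le C(\ell/\ell_0)^{\rho/2}.$$
If $\ell/\ell_0\to0$, Lemmas 3.2 and 4.2 show that $\psi-\langle\psi\rangle_{B_1}\to2\lambda\bar G_0\bar G\bar h$. The adjoint weight is treated in the same way. In all three cases, the derivative of $F$ tends to $\langle\Gamma_F,\bar h\rangle$.

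For $\varphi\in C_c^\infty$ we also have $\langle b\varphi,h\rangle\to\langle\varphi,\bar h\rangle$. Since the sequence $h$ is arbitrary, duality gives
$$\limsup\|\partial F/\partial\zeta-b\varphi\|_2\le C\|\Gamma_F-\varphi\|_2 .$$
Now $\nabla F=\sqrt{2\vartheta}\,\check\varrho*\partial F/\partial\zeta$. Apply Lemma 5.1 and let $\varphi\to\Gamma_F$. This gives convergence in probability. The variables are bounded, so convergence holds in $L^1$. ∎

**Proposition 5.3.** *Uniformly in $\ell\le\ell_0$ and $s\in[0,1]$, and with $Z=Z(\ell)$ as in (1.2),*
$$y_{ij}(\ell)=Z^{e(i,j)}+o(1),\qquad k_s(\ell)=\frac{Z^2}{(s+(1-s)Z)^2}+o(1).$$
*In particular, $\lambda=Z^4$ and $K_1=Z$ in the limit.*

*Proof.* Fix $n$, and let $\delta/\varepsilon\le\ell\le\varepsilon\ell_0$. The Gaussian covariance identity [24] and Lemma 5.2 give
$$\operatorname{Cov}\big(F(\xi),F'(\xi^s)\big)=\int_0^s\mathbb E\langle\nabla F(\xi),\nabla F'(\xi^{s'})\rangle\,ds'=2\vartheta K_s\langle\Gamma_F,\Gamma_{F'}\rangle+o(\vartheta).$$
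Conditioning on the good set changes this by $o(\vartheta)$.

We evaluate the inner products in Fourier variables $(\omega,\mathbf k)$. If $\pi_Q$ is the Fourier transform of $1_Q/|Q|$, then $\operatorname{av}|\hat\chi_{Q'}|^2=|\pi_{Q'}|^2-|\pi_Q|^2$. This is integrated against symbols that are homogeneous of parabolic degree $-4\rho=-(d+\rho)$. Each integral is therefore $n\log2$ times the integral of the symbol over $\{1\le|\mathbf k|\le e\}$, up to an error bounded in $n$. For $\alpha=|\mathbf k|^\rho$,
$$\int\frac{d\omega/2\pi}{(\alpha^2+Z^2\omega^2)^2}=\frac1{4Z\alpha^3},\qquad\int\frac{d\omega/2\pi}{(\alpha+iZ\omega)^3(\alpha-iZ\omega)}=\frac1{8Z\alpha^3}.$$
Also $(2\pi)^{-d}\int_{1\le|\mathbf k|\le e}\alpha^{-3}d\mathbf k=\beta/8$. With $\mathsf c=\beta\lambda^2/(8Z)$, we get
$$\operatorname{av}\|\Gamma_X\|^2=\operatorname{av}\|\Gamma_{X^*}\|^2=2\mathsf c\,n\log2+O(1),\qquad\operatorname{av}\langle\Gamma_X,\Gamma_{X^*}\rangle=\mathsf c\,n\log2+O(1).$$

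Insert these values in (5.1). Across a block of $n$ steps, the variable $x=\vartheta(\ell)/\varepsilon\le(1-\eta)/\beta$ increases by $(1+o(1))\vartheta n\log2$. So (5.1) is an Euler scheme for the system
$$\partial_x\log y_{ij}=e(i,j)\,\frac{\beta y_{21}^2}{8y_{11}}K_1,\qquad\partial_x\log k_s=2\,\frac{\beta y_{21}^2}{8y_{11}}K_s,$$
with error $O(n^{-1/2})+o(1)$ per unit of $x$. The scales below $\delta/\varepsilon$ and above $\varepsilon\ell_0$ contribute $O(\varepsilon\log(1/\varepsilon))$ in total.

The system is Lipschitz on the range of our quantities, with the supremum norm in $s$. The stated formulas solve it with initial value $1$: they give $K_s=sZ/(s+(1-s)Z)$ and $\partial_x\log Z=\beta Z^8/8$. Apply Gronwall's lemma, then let $\varepsilon\to0$ and finally $n\to\infty$. ∎

## 6 Nucleation

Let $(W_s)_{0\le s\le1}$ be a cylindrical Brownian motion on $L^2(\mathbb X)$ with filtration $(\mathcal F_s)$, so that $W_1$ is a white noise. The parameter $s$ is unrelated to physical time. We use two consequences of Girsanov's theorem [17, 21].

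- For every adapted $(h_s)$, the law of $W_1+\int h_s\,ds$ has entropy at most $\frac12\mathbb E\int\|h_s\|_2^2\,ds$ relative to $\mathbb P$.
- For every event $\mathcal N$ of positive probability there is, on a suitable filtered space, an adapted $(h_s)$ with $W_1+\int h_s\,ds\in\mathcal N$ almost surely and $\frac12\mathbb E\int\|h_s\|_2^2\,ds=\log(1/\mathbb P(\mathcal N))$.

Assume for the moment that $\mathbb P(\mathcal G)\to1$, and rescale at a box. For $\varphi\in C_c^\infty$, let $U^\varphi=1_{\mathcal G}\,b\varphi$, evaluated at $W_1$, and put $U^\varphi_s=\mathbb E[U^\varphi|\mathcal F_s]$. Two copies of $W_1$ that are independent given $\mathcal F_s$ have the law of $(\xi,\xi^s)$. Thus Lemma 5.1 gives
$$\langle U_s^\varphi,U_s^{\varphi'}\rangle\to k_s\langle\varphi,\varphi'\rangle\quad\text{in }L^1(\mathbb P).\tag{6.1}$$
If $f_s$ is $\mathcal F_s$-measurable, then conditional concentration and Proposition 3.4(2) give
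$$\mathbb E\big[\langle f_s,U^\varphi-U^\varphi_s\rangle^2\,\big|\,\mathcal F_s\big]\le C_\varphi\|f_s\|_2^2\big(\vartheta+\mathbb P(\mathcal G^c|\mathcal F_s)\big).\tag{6.2}$$

### 6.1 Persistence of the Good Set

**Proposition 6.1.** *Assume (A). There is $r>0$ such that, w.h.p., $\xi+h\in\mathcal G$ for all $h$ with $\|h\|_2\le r\vartheta(\ell_0)^{-1/2}$.*

*Proof. Step 1: one box.* Suppose first that $\mathbb P(\mathcal G)\ge1-\varepsilon$. Let $B$ have size $\ell\le\ell_0$. Let $\mathcal N_B$ be the set of noises within $L^2$ distance $r\vartheta(\ell_0)^{-1/2}$ of a point of $\mathcal G$ at which $\Psi_{B'}\ge1/2$ for some $B'$ near $B$. We claim that, for small $r$ and $\varepsilon$,
$$\mathbb P(\mathcal N_B)\le\exp\big(-(S-\eta/2)/\Theta(\ell)\big).\tag{6.3}$$

Suppose this fails along a sequence. Rescale at $B$, take the drift $(h_s)$ that leads to $\mathcal N_B$, and put $f_s=\sqrt{2\vartheta}\,\varrho*h_s$ and $f=\int f_s\,ds$. Then
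$$\mathbb E\int\|f_s\|_2^2\,ds\le4(S-\eta/2)Z(\ell)^{-8}.$$
Let $(\varphi_i)$ be an orthonormal basis of $L^2(\mathbb R^{1+d})$ consisting of test functions. By (6.2), $\langle f,U^{\varphi_i}\rangle-\int\langle f_s,U_s^{\varphi_i}\rangle\,ds\to0$ in probability. Use (6.1), the Cauchy–Schwarz inequality in $s$, and $\int_0^1k_s\,ds=Z$. For each fixed $n$ we obtain
$$\sum_{i\le n}\langle f,U^{\varphi_i}\rangle^2\le Z\int\|f_s\|_2^2\,ds+o(1)\quad\text{in probability}.$$

By Markov's inequality, $\int\|f_s\|_2^2\,ds\le4(S-\eta/3)Z^{-8}$ with probability bounded below. We can therefore select samples such that $W_1$ is a flat sequence in $\mathcal G$, $f$ is bounded in $L^2$, and $bf\rightharpoonup\bar f$ with
$$\mathcal C(\bar f)=\tfrac14Z^7\|\bar f\|_2^2\le S-\eta/3 .$$
The further shift allowed in the definition of $\mathcal N_B$ changes $\bar f$ by at most $\sqrt2\,rZ$ in $L^2$. For small $r$, the total cost is at most $S-\eta/4$. This contradicts Proposition 4.4 and proves (6.3).

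*Step 2: all boxes.* For each $\ell=2^{-k}\ell_0$, cover $\mathbb X$ by $CT\ell^{-d-\rho}$ boxes of size $\ell$. Let $\mathcal N$ be the $r\vartheta(\ell_0)^{-1/2}$-neighbourhood of $\{\Psi=1\}$. By (6.3) and (A),
$$\mathbb P(\mathcal N)\le C\sum_{k\ge0}\exp\Big(-\frac{\eta\,2^{k\varepsilon}}{2\Theta(\ell_0)}\Big)\le\varepsilon^2,$$
since $\Theta(\ell_0)\le\varepsilon/(\beta\eta)$.

By the Gaussian isoperimetric inequality [7], the $1$-neighbourhood of the small set $\{\Psi\ge1\}$ has at least twice its probability. By Lemma 2.3, the added points lie in $\mathcal N$. We have shown that
$$\mathbb P(\mathcal G)\ge1-\varepsilon\quad\Longrightarrow\quad\mathbb P(\Psi\ge1)\le\mathbb P(\mathcal N)\le\varepsilon^2.\tag{6.4}$$

*Step 3: continuity.* For small fixed $\varepsilon$, (6.4) holds for every intensity $\theta'\in(0,\theta]$, with its own $c_0$. Consider the set of $\theta'\in[0,\theta]$ for which $\mathbb P(\mathcal G)\ge1-\varepsilon$. It contains $0$, where $\Psi\le1/2$. It is closed, by Fatou's lemma and the closedness of $\mathcal G$. It is open, by (6.4) and the openness of $\{\Psi<1\}$. So it contains $\theta$. The assertion holds on $\mathcal G\setminus\mathcal N$. ∎

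In particular, all results of Section 5 hold under (A) alone.

### 6.2 Explosion

**Proposition 6.2.** *Assume (A).*

*(i) On $\mathcal G$, we have $c_0-C\ell_0^{-2\rho}\le E([0,\ell_0^\rho])\le E([0,T/2])<c_0$.*

*(ii) Let $\ell\ge\delta/\varepsilon$ satisfy $\ell/\ell_0\to0$ and $\liminf(\ell/\ell_0)^\varepsilon>0$. Let $0<\nu=o(\ell^{-2\rho})$ and $\eta'>0$. For the non-periodic noise, w.h.p.,*
$$E([0,t])>c_0+\nu,\qquad\text{where }t=\ell^{d+\rho}e^{(S+\eta')/\Theta(\ell)}.$$

*Proof.* Rescale a good configuration. Suppose that on some time interval there is a solution $u+v$ with an additional forcing $f$, so that $(L-2u)v=v^2+f$. Test this against $b\chi^2\varpi$, where $\chi(t)$ is a cutoff. Since $\mathcal D(\chi^2\varpi)=\chi(\chi\mathcal D\varpi-2\chi'b\varpi)$, Young's inequality gives
$$\iint b\chi^2\varpi\,\big(\tfrac12v^2+f\big)\le C_\chi.\tag{6.5}$$
At size $\ell_0$, this excludes large constant $f$. Together with $E^{\rm per}<c_0$, it proves (i).

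*An explosive drift.* For (ii), rescale at size $\ell$. Take a function $h$ and a time interval $I$ from Lemma 4.1(ii), with $\mathcal C(h)\le S+\eta'/4$. Use the drift $h_s=U^h_s/(Z\sqrt{2\vartheta})$. By (6.1), the shifted law has relative entropy at most
$$(1+o(1))\frac{\|h\|_2^2}{4\vartheta Z}=\frac{\mathcal C(h)+o(1)}{\Theta(\ell)} .$$
The added forcing $f=Z^{-1}\varrho*\int U_s^h\,ds$ is nonnegative and bounded in $L^2$. By (5.2), (6.1) and (6.2), $bf\rightharpoonup h$ in probability.

We claim that the shifted noise has $E(I)>c_0+\nu$ w.h.p., in the original units. Otherwise, along a flat sequence of samples, it admits a solution $u+v$ on $I$ with counterterm $c_0+2\nu$. The rescaled value of $\nu$ tends to zero. By (6.5), $w=v/a$ satisfies the hypotheses of Lemma 3.2. Truncating $w^2$ before passing to the limit gives $\bar L\bar w\ge\lambda\bar w^2+h$. This contradicts Lemma 4.1(ii).

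*Counting locations.* Let $\mathcal S$ be the set of $\xi$ such that $E^{\rm per}<c_0$ on the entire $L^2$ ball of radius $\frac r2\vartheta(\ell_0)^{-1/2}$ around $\xi$. This set is convex. It is also decreasing, because $\varrho\ge0$. Let $O$ be a fixed rescaled box containing $\operatorname{supp}h$, and define
$$\mathcal E=\big\{\xi:\ E(I)>c_0+\nu,\ \ \xi-R\vartheta^{-1/2}1_O\in\mathcal S\big\}.$$
The $L^p$ bound on $b$ gives
$$\Big\|\Big(\int h_s\,ds-R\vartheta^{-1/2}1_O\Big)_+\Big\|_2\le CR^{-1}\vartheta^{-1/2}.$$
Also $\vartheta\asymp\vartheta(\ell_0)$. For large fixed $R$, Proposition 6.1 therefore shows that the shifted noise lies in $\mathcal E$ w.h.p. The entropy inequality yields
$$\mathbb P(\mathcal E)\ge e^{-(S+\eta'/2)/\Theta(\ell)} .$$

There are at least $C^{-1}\ell^{-d}$ disjoint spatial translates $O_i$ of $O$, with corresponding events $\mathcal E_i$. Suppose $\xi$ belongs to $n$ of them. By convexity, $\xi-R\vartheta^{-1/2}n^{-1}\sum1_{O_i}\in\mathcal S$. This point is at distance $C(n\vartheta)^{-1/2}$ from $\xi$, whereas $E^{\rm per}(\xi)>c_0$. Hence $n\le C$, and
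$$\mathbb P\big(E(I)>c_0+\nu\big)\ge C^{-1}\ell^{-d}e^{-(S+\eta'/2)/\Theta(\ell)} .$$
This event depends only on the noise in a time window of length $O(\ell^\rho)$. Independent trials in separated windows prove (ii). ∎

## 7 The Subcriticality Limit

For $\ell=e^{-\sigma/\varepsilon}$, we have
$$\frac{\varepsilon S}{\Theta(\ell)}=f_g(\sigma)+D\sigma,\qquad Z(\ell)^{-8}=\frac{f_g(\sigma)+D\sigma}{f_g(\sigma)+D\sigma+S\beta},\qquad d+\rho=D+\frac\varepsilon3 .$$
Let $\ell_0=e^{-\sigma_0/\varepsilon}$ and $\varepsilon\log T\le C$. The last two conditions of (A) then hold for some $\eta>0$ as soon as
$$f_g(\sigma_0)+D\sigma_0\ge C^{-1},\qquad f_g(\sigma)-\varepsilon\log T\ge C^{-1}(1+\sigma)\quad(\sigma\ge\sigma_0).\tag{7.1}$$
The first two conditions of (A) will be immediate in each application.

### 7.1 Below the Threshold

**Theorem 7.1.** *Fix $g\in(0,g_c)$. Then $E-c_*$ is tight as $\varepsilon\to0$. If $\nu\to\infty$ and $\varepsilon\log\nu\to0$, then, in probability,*
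$$\tau(c_*-\nu)\to0,\qquad\varepsilon\log\tau(c_*+\nu)\to\min_{\sigma\ge0}f_g(\sigma).$$

*Proof.* Choose $\ell_0^{-2\rho}=\sqrt\nu$ and $T=e^{s/\varepsilon}$, with $0<s<\min_{\sigma\ge0}f_g$. Then (7.1) holds. By Propositions 6.1 and 6.2(i), w.h.p.,
$$c_0-C\sqrt\nu\le E([0,\ell_0^\rho])\le E\le E([0,T/2])<c_0 .$$
Hence $c_*\in[c_0-C\sqrt\nu,c_0]$, and $|E-c_*|\le C\sqrt\nu$ w.h.p. Since $\nu$ may diverge arbitrarily slowly, $E-c_*$ is tight. Lemma 2.1 also gives $\tau(c_*-\nu)\le\ell_0^\rho$ and $\tau(c_*+\nu)\ge T/2$ w.h.p.

For the remaining bound, apply Proposition 6.2(ii) with $\ell=e^{-\sigma/\varepsilon}$ and any fixed $\sigma>0$. It gives $\varepsilon\log\tau(c_*+\nu)\le f_g(\sigma)+o(1)$ in probability. Optimise over $s$ and $\sigma$. ∎

**Theorem 7.2.** *Fix $g\in(0,g_c)$, and let the noise have time period $2$. Let $\ell\to0$ with $\ell^\varepsilon\to1$. There are deterministic constants $c=c_*+O(\ell^{-2\rho})$ and $\bar u$ such that (1.1) has a stable periodic solution $u$ w.h.p., and*
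$$(2\theta)^{-1/2}\ell^\rho\big(u(\ell^\rho t,\ell x)-\bar u\big)$$
*converges in law, against any finite family of test functions, to the stationary solution on $\mathbb R^{1+d}$ of*
$$Z\,\partial_tv=-(-\Delta)^{d/6}v-v+\sqrt Z\,\xi,\qquad Z=(1-\beta g)^{-1/8}.$$

*Proof.* Take $T=2$, $\ell_0=\ell$, $c=c_0$ and $\bar u=\mathbb E_{\mathcal G}\langle u\rangle_{\mathbb X}$. Condition (7.1) holds, and Propositions 6.1 and 6.2(i) give existence and the estimate on $c$.

Let $F$ be the Lipschitz extension of $(2\theta)^{-1/2}\iint\varphi u$, in rescaled variables. Here $\mu=1$ and $\vartheta/\theta\to1$. By Lemma 5.2 and Proposition 5.3,
$$\int_0^1\mathbb E\big[\langle\nabla F(\xi),\nabla F(\xi^s)\rangle\,\big|\,\xi\big]ds\to Z\|\bar G^*\varphi\|_2^2\quad\text{in }L^1 .$$
The Malliavin–Stein criterion [24] states that such convergence implies that $F-\mathbb EF$ is asymptotically normal with this variance. Also $\mathbb EF-\mathbb E_{\mathcal G}F\to0$. Linearity in $\varphi$ gives joint convergence. ∎

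### 7.2 Above the Threshold

**Theorem 7.3.** *Let $g=\theta/\varepsilon$ satisfy $\liminf g>g_c$, and let $\sigma_*$ be the largest zero of $f_g$. For every $\alpha>0$,*
$$\mathbb P\big(|E-c_*|\le e^{2\rho(\sigma_*+\alpha)/\varepsilon}\big)\to1,\qquad\sup_{c\in\mathbb R}\mathbb P\big(|E-c|\le e^{2\rho(\sigma_*-\alpha)/\varepsilon}\big)\to0 .$$
*In particular, no deterministic centring makes $E$ tight. If $\theta\in(0,1]$ is fixed, then, in probability,*
$$|E-c_*|^{\varepsilon/(2\rho)}=(1+o(1))\,\frac{D\theta}{S}\,\frac{\log(1/\varepsilon)}\varepsilon .$$

*Proof.* We may take $\alpha$ small and lose constant multiples of it. We have
$$f_g(\sigma_*+x)=(D\sigma_*+S\beta)(e^x-1)-Dx .$$
Moreover, $\sigma_*>\log(Dg/S)$, which exceeds $1-S\beta/D$ by a fixed margin. Hence $f_g'(\sigma_*)\asymp\sigma_*$, uniformly even if $g\to\infty$. Since $\theta\le1$, we also have $e^{\sigma_*}\le C\varepsilon^{-1}\log(1/\varepsilon)$. So all lengths used below exceed $\delta/\varepsilon$.

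For the first assertion, take $T=2$ and $\sigma_0=\sigma_*+\alpha$. Then (7.1) holds. Propositions 6.1 and 6.2(i) give $|E-c_*|\le C\ell_0^{-2\rho}$ w.h.p.

For the second assertion, take
$$\sigma_0=\sigma_*-2\alpha,\qquad T=\ell_0^\rho e^{\alpha/\varepsilon},\qquad\nu=\ell_0^{-2\rho},\qquad\Delta=\nu e^{-\alpha/\varepsilon}.$$
Here $\varepsilon\log T\le-\rho\sigma_*/2$, while $f_g\ge-C\alpha\sigma_*$ on $[\sigma_0,\sigma_*]$. So (7.1) holds for small $\alpha$. Since $f_g(\sigma_*-\alpha)\le-\alpha\sigma_*/C$, Proposition 6.2(ii) with $\ell=e^{-(\sigma_*-\alpha)/\varepsilon}$ gives
$$E>c_0+2\nu\quad\text{w.h.p.}\tag{7.2}$$

Cover $[0,1]$ as in Lemma 2.1 by $n\asymp1/T$ intervals $I_i$ of a common length in $[T/4,T/2]$. Put $E'=\max_iE(I_i)$, so that $|E-E'|\le CT^{-2}=o(\Delta)$. By (7.2), it suffices to show that $\mathbb P(c<E'\le c+\Delta)\to0$ uniformly in $c\ge c_0+\nu$.

Let $\pi(c)=\mathbb P(E(I_1)>c)$, and let $x(c)$ be the standard normal quantile of $1-\pi(c)$. Ehrhard's inequality [16] states that the normal quantile of the Gaussian measure is concave under Minkowski combinations of convex sets. Since $E(I_1)$ is convex in the noise, $x$ is concave. Propositions 6.1 and 6.2(i) give $x(c_0)\ge0$. Therefore
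$$x(c+\Delta)-x(c)\le x(c)\,\Delta/\nu\qquad(c\ge c_0+\nu).$$

If $\pi(c)\le n^{-2}$, a union bound suffices. Otherwise $x(c)^2\le4\log n\le C\varepsilon^{-2}$. Since $\Delta/\nu=e^{-\alpha/\varepsilon}$, it follows that $\pi(c)/\pi(c+\Delta)\to1$ uniformly. The variables $E(I_i)$ with indices in one residue class modulo $3$ are independent. Hence
$$\mathbb P(c<E'\le c+\Delta)\le n\big(\pi(c)-\pi(c+\Delta)\big)\big(1-\pi(c+\Delta)\big)^{n/3-2}\le C\Big(\frac{\pi(c)}{\pi(c+\Delta)}-1\Big)\to0 .$$
This proves the second assertion.

Finally, for fixed $\theta$, the equation $e^{\sigma_*}=g(\beta+D\sigma_*/S)$ gives $e^{\sigma_*}\sim(D\theta/S)\,\varepsilon^{-1}\log(1/\varepsilon)$. ∎

## References

[1] D. R. Adams. A note on Riesz potentials. *Duke Math. J.* 42, 1975.

[2] A. Andreassen, W. Frost and M. D. Schwartz. Scale invariant instantons and the complete lifetime of the Standard Model. arXiv:1707.08124.

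[3] M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40, 1987.

[4] P. Baras and M. Pierre. Critère d'existence de solutions positives pour des équations semi-linéaires non monotones. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 2, 1985.

[5] N. Berglund and Y. Bruned. BPHZ renormalisation and vanishing subcriticality asymptotics of the fractional $\Phi^3_d$ model. arXiv:1907.13028.

[6] N. Berglund and C. Kuehn. Model spaces of regularity structures for space-fractional SPDEs. arXiv:1701.03066.

[7] V. I. Bogachev. *Gaussian Measures*. American Mathematical Society, 1998.

[8] Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer. Renormalising SPDEs in regularity structures. arXiv:1711.10239.

[9] Y. Bruned, M. Hairer and L. Zambotti. Algebraic renormalisation of regularity structures. *Invent. Math.* 215, 2019.

[10] G. Cannizzaro and F. Toninelli. Lecture notes on stationary critical and super-critical SPDEs. arXiv:2403.15006.

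[11] F. Caravenna, R. Sun and N. Zygouras. The critical 2d stochastic heat flow and related models. arXiv:2412.10311.

[12] A. Chandra and M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

[13] X. Chen, Z.-Q. Chen, T. Kumagai and J. Wang. Homogenization of symmetric stable-like processes in stationary ergodic medium. arXiv:2003.08581.

[14] Y. Deng and H. Shen. The four-dimensional Anderson model: a case study for critical SPDEs. arXiv:2607.10105.

[15] P. Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

[16] A. Ehrhard. Symétrisation dans l'espace de Gauss. *Math. Scand.* 53, 1983.

[17] H. Föllmer. Time reversal on Wiener space. In *Lecture Notes in Math.* 1158, Springer, 1986.

[18] S. Gabriel and T. Rosati. Fluctuations in the weakly coupled 4D Anderson Hamiltonian. arXiv:2602.22509.

[19] M. Hairer. A theory of regularity structures. *Invent. Math.* 198, 2014.

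[20] C. E. Kenig and F. Merle. Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schrödinger equation in the radial case. *Invent. Math.* 166, 2006.

[21] J. Lehec. Representation formula for the entropy and functional inequalities. *Ann. Inst. H. Poincaré Probab. Stat.* 49, 2013.

[22] E. H. Lieb. Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities. *Ann. of Math.* 118, 1983.

[23] P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. *Invent. Math.* 237, 2024.

[24] I. Nourdin and G. Peccati. *Normal Approximations with Malliavin Calculus*. Cambridge University Press, 2012.

[25] E. M. Stein. *Harmonic Analysis*. Princeton University Press, 1993.

[26] I. M. Suslov. Development of $(4-\epsilon)$-dimensional theory for the density of states near the Anderson transition. arXiv:cond-mat/9912307.
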